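\documentclass[10pt]{amsproc}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\def\K{\mathbf{k}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\f{\mathcal{F}}
\def\A{\mathcal{A}}
\def\Hc{\mathcal{H}}
\def\Q{\mathcal{Q}}
\def\bQ{\mathbf{Q}}
\def\bS{\mathbf{S}}
\def\bC{\mathbf{C}}
\def\oc{\mathcal{OC}}
\def\OC{\mathbf{OC}}
\def\Surf{\mathrm{Surf}}
\def\CH{\mathrm{CH}}
\def\disc{\mathrm{disc}}
\def\ainf{A_\infty}
\def\Lot{\otimes^{\mathbb L}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Ganatra showed that the open-closed map, from the Hochschild complex of a compact or wrapped Fukaya category to Floer cochains, respects circle actions up to coherent homotopy. We prove that it respects the operations attached to Riemann surfaces of every genus, with any positive numbers of inputs and outputs: it is a morphism of chain-level topological conformal field theories. This holds in every characteristic, with no smoothness, properness or generation hypothesis. The field theory on Hochschild chains is built from counts of discs alone. Hence, whenever the open-closed map is an isomorphism, discs determine the closed Floer field theory in all genera.
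\end{abstract}

\title{Hochschild homology, open-closed maps, and Floer field theories in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The circle action on the Floer complex $CF^*(M)$ of a symplectic manifold $M^{2n}$ is the smallest piece of a much larger expected structure. Let $\mathcal M^{fr}_{g,p+q}$ be the moduli space of connected genus $g$ Riemann surfaces with $p$ incoming and $q$ outgoing parametrized boundary circles. Floer's equation over families of such surfaces should give operations
\begin{equation}\label{ops}
C_{-*}(\mathcal M^{fr}_{g,p+q})\otimes CF^*(M)^{\otimes p}\to CF^*(M)^{\otimes q}[2n(g+q-1)],\qquad p,q\geq 1,
\end{equation}
coherently compatible with gluing and permutations. The circle action is the case $(g,p,q)=(0,1,1)$.

Ganatra \cite[Theorem 1]{Ga} proved that the open-closed map
\[
\oc:\CH_*(\f)\to CF^{*+n}(M)
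\]
of the Fukaya category $\f$ is coherently compatible with this one case, the circle acting on Hochschild chains through Connes' operator. Our main result treats all $(g,p,q)$ at once.

We use \emph{open-closed field theories}, defined in \S\ref{sec:ft}. Such a theory $\Psi$ has an underlying $\ainf$ category $\A_\Psi$ and a closed complex $\Psi(c)$. The latter carries the operations \eqref{ops}, and in particular is an $S^1$-complex in the sense of \cite{Ga}.

\begin{thm}\label{main}
Under the assumptions $(\star)$ below, there is a geometrically defined morphism of open-closed field theories
\[
\OC:\Hc\to\Phi
\]
with the following properties.
\begin{enumerate}
\item[(i)] $\Phi$ is defined by counting solutions of Floer's equation on surfaces of all genera. Its category $\A_\Phi$ is quasi-equivalent to $\f$, and $\Phi(c)\simeq CF^*(M)$ as $S^1$-complexes.
\item[(ii)] $\Hc$ is defined using only counts of discs with boundary punctures, and $\OC$ induces a quasi-isomorphism $\A_\Hc\to\A_\Phi$.
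\item[(iii)] There is an equivalence of $S^1$-complexes $\CH_*(\f)[-n]\simeq\Hc(c)$ under which $\OC:\Hc(c)\to\Phi(c)$ is the open-closed map.
\end{enumerate}
\end{thm}

Restricting to cylinders gives an $S^1$-equivariant enhancement of $\oc$, which is the conclusion of \cite[Theorem 1]{Ga}. Restricting to genus zero surfaces with one output gives:

\begin{cor}\label{cor:e2}
The open-closed map is a morphism of non-unital algebras over chains on the framed little discs operad.\qed
\end{cor}

A morphism of field theories is an equivalence as soon as it is one on the category and on the closed complex. Therefore:

\begin{cor}\label{cor:discs}
If $[\oc]$ is an isomorphism, then $\OC$ is an equivalence. In that case the whole Floer field theory $\Phi$, including all operations \eqref{ops}, is determined by counts of discs.\qed
\end{cor}

The usual criterion for $[\oc]$ to be an isomorphism is that its image contain the unit \cite{Ga13}.

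\begin{center}
{\bf $(\star)$ Assumptions on $M$, $\f$ and $CF^*(M)$:}
\end{center}
Fix a field $\K$ and a finite collection of oriented Spin Lagrangians. We work in the three settings of \cite{Ga}.
\begin{enumerate}
\item $M$ is closed. Either $M$ and the Lagrangians are monotone, with a common count of Maslov index two discs, or $M$ is symplectically aspherical and each $L$ bounds no non-constant $J_L$-holomorphic disc for some compatible $J_L$. For convergence, either $\K$ is a Novikov field and curves are weighted by topological energy, or area is a fixed multiple of Maslov index on all compact surfaces each of whose boundary circles lies on one of the Lagrangians.
\item $M$ is Liouville, $\f$ is the wrapped Fukaya category of exact conical Lagrangians, and $CF^*(M)$ is the symplectic cochain complex.
\item $M$ is the completion of a Liouville domain $\bar M$, the Lagrangians are compact and exact, and $CF^*(M)$ is the Floer complex of small negative slope, which computes $H^*(\bar M,\partial\bar M)$.
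\end{enumerate}

\begin{rem}
In case (2) we use Hamiltonians linear at infinity and define $\f$ by localization (see \S\ref{sec:compare}), whereas \cite{Ga} uses a quadratic Hamiltonian. We do not revisit the comparison between these standard models. Nor do we compare the higher terms of our $S^1$-equivariant enhancement with the particular ones constructed in \cite{Ga}.
\end{rem}

\begin{rem}
The discs defining $\Hc$ have any positive number of outputs. Their counts are operations of the type that make up a pre-Calabi-Yau structure \cite{KTV}. One expects that, when $\oc$ hits the unit, they are determined by the smooth Calabi-Yau structure of \cite{Ga}, and that $\Hc$ agrees with the combinatorial field theory of \cite{KTV}. Neither statement is proved here.
\end{rem}

\subsection{Relation to earlier work}
The cyclic open-closed map is known, in various settings, to respect connections and pairings \cite{GS} and to be compatible with its $\Z/p$-equivariant analogue \cite{Ch}. Operations on symplectic cohomology from individual surfaces are constructed in \cite{Ri}; the chain-level structure with higher genus and several outputs is listed as missing in \cite[\S2.6.4]{Ab15}. Abouzaid, Groman and Varolgunes \cite{AGV} constructed the closed operations with $g=0$ and $q=1$. We take from them the idea of removing the dependence on Floer data by a Kan extension. Hirschi and Hugtenburg \cite{HH} constructed an open-closed Deligne-Mumford field theory, using differential forms, for one Lagrangian in an arbitrary closed symplectic manifold. They leave its comparison with the field theory on Hochschild chains as a conjecture.

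The strategy of inducing a field theory from its open part, and the conjecture that Floer theory on a closed manifold fits this pattern, are due to Costello \cite{Co}. The algebra was extended to general coefficients in \cite{WW,BSZ}, and our Proposition \ref{prop:tether} adapts their key step; arc complexes are used for the same purpose in \cite{BSZ}. These works allow surfaces without outputs. That forces the category to be proper, and so excludes most wrapped categories. Our Theorem \ref{thm:discs} is a space-level relative of the comparisons between acyclic ribbon quivers and ribbon graphs in \cite{KTV,Me}.

\subsection{Outline of paper}
In \S\ref{sec:ft} we define field theories. In \S\ref{sec:floer} we construct $\Phi$, by freely attaching cells of Floer data until every homotopy that we need exists. Freeness is what avoids equivariant transversality. In \S\ref{sec:open} we prove that discs generate the open sector. In \S\ref{sec:oc} we identify $\Hc(c)$ with Hochschild chains and prove Theorem \ref{main}. Orientations are treated in the appendix.

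\subsection{Conventions}
Complexes are cohomological and $\Z/2$-graded. They are $\Z$-graded if $c_1(M)=0$ and the Lagrangians carry gradings inducing their orientations. We follow the Koszul rule; the conventions of \cite{Ga,Se} differ by the usual sign twists. An $S^1$-complex has operators $\delta_k$ of degree $1-2k$, $k\ge0$, with $\sum_i\delta_i\delta_{k-i}=0$. As an $S^1$-complex, $\CH_*$ means the quasi-isomorphic non-unital complex $\CH^{nu}_*$ with Connes' operator $B$ \cite[\S\S3.1--3.2]{Ga}. We use the standard compactness and gluing theorems for Floer's equation; see \cite{Se,AS,Sh}.

\section{Complexes with surface operations}\label{sec:ft}

\subsection{Cobordisms}
A \emph{colour} is either the symbol $c$ (closed) or an ordered pair $(L,L')$ of our Lagrangians (open). The letters $a,b$ denote finite lists of colours, and $ab$ is concatenation.

A \emph{cobordism} $\Sigma$ from $a$ to $b$ is a compact oriented surface with corners. Its boundary consists of \emph{ends} and \emph{free boundary}. The ends are parametrized collared circles and intervals, the inputs indexed by $a$ and the outputs by $b$. The components of the free boundary are labelled by Lagrangians, compatibly with the colours. We require:
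\begin{equation}\label{positive}
\text{every component has an output, and also has an input or some free boundary.}
\end{equation}
This condition is preserved by gluing.

Let $\Gamma(\Sigma)$ be the group of isotopy classes of diffeomorphisms preserving the labels and fixing the ends. We use two classical facts \cite{ES,Gr}, which apply because every component has an end. First, the components of this diffeomorphism group are contractible. Second, the stabilizer in $\Gamma(\Sigma)$ of an ordered system of disjoint oriented non-trivial arcs is the mapping class group of the cut surface.

A \emph{PROP} is a symmetric monoidal category whose objects are lists of colours. A \emph{graph} is a finite directed graph with coloured edges and no directed cycle, with orderings of its input legs, of its output legs, and of the incoming and outgoing edges at each vertex. Graphs with vertices labelled by generators are the morphisms of a free PROP. All our vertices have an outgoing edge, so each is joined by a directed path to an output leg. Hence
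\begin{equation}\label{rigid}
\text{a graph has no non-trivial automorphism fixing its output legs.}
\end{equation}

Let $\Surf(a,b)$ be the following groupoid. An object is a graph from $a$ to $b$ with vertices labelled by connected cobordisms. It determines a cobordism by gluing, an edge meeting no vertex being read as a strip or cylinder. Morphisms are isotopy classes of diffeomorphisms of the glued cobordisms. Grafting and disjoint union make $\Surf$ a strict PROP in groupoids. The nerve $N\Surf(a,b)$ is equivalent to $\coprod_\Sigma B\Gamma(\Sigma)$. For connected $\Sigma$ without free boundary, $B\Gamma(\Sigma)\simeq\mathcal M^{fr}_{g,p+q}$.

\subsection{Field theories}
Choose a complex structure on $\Sigma$ and attach half-infinite strips or cylinders, with $s\to+\infty$ at inputs and $s\to-\infty$ at outputs. Let $\bar\partial_\Sigma$ be the Cauchy-Riemann operator on $\C^n$-valued functions that are real on the free boundary, with Sobolev norms weighted by $e^{-\epsilon s}$ on the ends. Let $\lambda_\Sigma$ be the $\K$-line of orientations of its determinant, placed in degree $-\operatorname{ind}\bar\partial_\Sigma$. These lines form a local system $\lambda$ on $\Surf$, with associative gluing isomorphisms.

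The line $\lambda_\Sigma$ is canonically trivial in three cases that we need.
\begin{itemize}
\item Without free boundary the operator is complex linear. The degree is $2n(g+q-1)$ if $\Sigma$ is connected.
\item For a disc with open ends and one output, the operator is invertible.
\item For an annulus with one closed output and otherwise open inputs, the operator is injective with cokernel $\C^n/\R^n$. The degree is $n$.
\end{itemize}

Normalized chains and the shuffle product give a dg PROP
\[
\bS(a,b)=C_{-*}(N\Surf(a,b);\lambda).
\]

\begin{defn}[cf.\ \cite{Co}]
An \emph{open-closed field theory} is a lax symmetric monoidal dg functor $\Psi$ from $\bS$ to complexes whose structure maps $\K\to\Psi(\emptyset)$ and $\Psi(a)\otimes\Psi(b)\to\Psi(ab)$ are quasi-isomorphisms. A \emph{morphism} is a monoidal natural transformation. It is an \emph{equivalence} if it is a quasi-isomorphism on every list.
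\end{defn}

\subsection{Induction}
Let $\pi:\mathbf P\to\bS$ be a map of dg PROPs, possibly with different colours, and let $F$ be a symmetric monoidal dg functor from $\mathbf P$ to complexes. Let $\mathfrak S\subset\mathbf P$ be the linearized groupoid of permutations of lists. For a right $\mathbf P$-module $N$, let $N\Lot_{\mathbf P}F$ be the total complex of the bar construction
\[
[j]\mapsto N\otimes_{\mathfrak S}\mathbf P^{\otimes_{\mathfrak S}j}\otimes_{\mathfrak S}F.
\]
We use this only when $N$ and the representable modules are semi-free over $\mathfrak S$. That will always follow from \eqref{rigid}. Put
\[
\pi_!F(b)=\bS(\pi-,b)\Lot_{\mathbf P}F,\qquad F'(b)=\mathbf P(-,b)\Lot_{\mathbf P}F .
\]

\begin{lem}\label{lem:bar}
The functor $-\Lot_{\mathbf P}F$ preserves quasi-isomorphisms of such modules. The functors $\pi_!F$ and $F'$ are lax symmetric monoidal, and there are monoidal natural transformations
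\begin{equation}\label{zigzag}
F\xleftarrow{\ \sim\ }F'\longrightarrow(\pi_!F)\circ\pi .
\end{equation}
\end{lem}
\begin{proof}
A quasi-isomorphism of semi-free $\mathfrak S$-modules is a homotopy equivalence, so filtering by $j$ proves the first claim. Concatenation of lists makes each bar degree lax monoidal in $b$. This structure is symmetric because the tensor products are over $\mathfrak S$, and it passes to total complexes by the shuffle product. The left map in \eqref{zigzag} is the augmentation of the bar resolution, and the right one is induced by $\pi$.
\end{proof}

\section{Surface operations on Floer complexes}\label{sec:floer}

\subsection{Floer data}
In the Liouville cases, let $\theta$ be the Liouville form and $r$ the radial coordinate, with $\bar M=\{r\le1\}$. We arrange that compact Lagrangians lie in $\{r<1\}$ and that $\theta$ vanishes on the others where $r\ge1$. Assign a slope $w_i$ to each integer $i\ge1$, called a \emph{level}. In case (2) put $w_i=iw$, with $w>0$ chosen so that no $w_i$ is the length of a Reeb orbit or chord. In case (3) put $w_i=-\epsilon/i$, with $\epsilon$ smaller than all Reeb periods. In case (1) we keep the levels but ignore all conditions at infinity.

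Fix a compatible $J_L$ for each $L$, as in $(\star)$ in the aspherical case. All almost complex structures are compatible, of contact type on $\{r\geq 1\}$, and equal to $J_L$ over boundary points labelled $L$. For each colour $x$ and level $i$, choose a time-dependent pair $(H,J)$ with non-degenerate orbits or chords, regular Floer trajectories, and $H=w_ir$ for $r\ge1$. This gives a finite-dimensional complex $CF(x,i)$. For a list $a$ of colours with levels, $CF(a)$ is the tensor product. We write $(b,i)$ for the list $b$ with all levels equal to $i$.

Let $\Sigma$ be a connected cobordism with levels on its ends. A \emph{Floer datum} on $\Sigma$ consists of a complex structure, a family $J$, and a form $K\in\Omega^1(\Sigma;C^\infty(M))$, such that:
\begin{itemize}
\item $K(\xi)|_L=0$ for $\xi$ tangent to free boundary labelled $L$;
\item along each end, the datum agrees to infinite order with the standard complex structure and the pair $(H\,dt,J)$ of that end;
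\item for $r\ge1$ we have $K=r\alpha$, with $\alpha\in\Omega^1(\Sigma)$ and $d\alpha\le0$. In case (2), $\alpha$ also restricts to zero on the free boundary.
\end{itemize}
Call $\Sigma$ \emph{allowed} if it has a Floer datum.

\begin{lem}\label{lem:data}
The space of Floer data on an allowed $\Sigma$ is smoothly contractible. In case (1) every $\Sigma$ is allowed. In case (2), $\Sigma$ is allowed exactly when the sum of the output slopes is at least the sum of the input slopes. In case (3), it is allowed exactly when this inequality holds or there is free boundary. In particular, for fixed input levels, $\Sigma$ is allowed once its output levels are large.
\end{lem}
\begin{proof}
The forms $K$ make up a convex set. The complex structure and $J$ are sections of bundles with smoothly contractible fibres, prescribed over a closed subset. The only obstruction to existence is $\alpha$.

When $\alpha$ vanishes on the free boundary, Stokes' theorem gives $\int d\alpha=\sum w_{in}-\sum w_{out}$. Conversely, any two-form supported in the interior with this integral is $d\alpha$ for some such $\alpha$. If $\alpha$ is unconstrained on a non-empty free boundary, it can be taken closed. For the last claim in case (3), note that by \eqref{positive} a cobordism without free boundary has an input, whose slope is negative, while $w_i\to0$.
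\end{proof}

\subsection{Families of broken surfaces}
We record breaking by length parameters, in the manner of Boardman and Vogt \cite{BV}. A \emph{seam} in $\Sigma$ is a parametrized, collared, co-oriented circle or arc, disjoint from the ends; arcs end on the free boundary. It has a colour, a level and a parameter $\rho\in[0,1]$. If $\rho>0$, the Floer datum must agree along the seam, to infinite order, with the translation-invariant datum of that colour and level. Seams with $\rho=0$ are disregarded.

Given disjoint seams, the \emph{completion} of $\Sigma$ is obtained by attaching half-infinite ends and inserting a neck of length $\rho/(1-\rho)$ at each seam. A seam with $\rho=1$ is \emph{broken}. We call $\Sigma$ itself the \emph{core}. A \emph{solution} is a finite energy solution of $(du-X_K)^{0,1}=0$ on the completion, with the given boundary conditions and with matching limits across broken seams.

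In the Liouville cases, the integrated maximum principle \cite[Lemma 7.2]{AS}, applied at regular values of $r\circ u$ tending to $1$, shows that all solutions lie in $\bar M$. In case (3) it needs no boundary condition on $\alpha$, because the free boundary does not meet $u^{-1}\{r\geq1\}$.

A \emph{family} over a space is a bundle of cores with continuously varying Floer data, together with, locally on the base, finitely many disjoint seams varying continuously with their parameters.

A \emph{smooth complex} is a CW complex with the following additional structure. For a $k$-cell $e$ with characteristic ball $P_e$, let $P_e^\circ\subset P_e$ be the complement of the preimage of the $(k-2)$-skeleton. Then $P^\circ_e$ is a smooth manifold with boundary, and its boundary maps to the open $(k-1)$-cells by a local diffeomorphism. Subcomplexes, covers, products and cones of smooth complexes are smooth.

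A family over a smooth complex is \emph{smooth} if:
\begin{itemize}
\item its data and seam parameters are smooth over each $P_e^\circ$;
\item the set of broken seams is constant over each open cell;
\item the seams that newly break at a point of $\partial P_e^\circ$ have a common parameter $\rho$ near that point, and $1-\rho$ is a boundary defining function.
\end{itemize}
Functions and bundle trivializations can be made smooth on each $P_e^\circ$ by approximation, one skeleton at a time.

\subsection{Cellular PROPs}

\begin{defn}
A \emph{cellular PROP} $\Q$ is a PROP in smooth complexes, coloured by colours with levels, with the following structure.
\begin{enumerate}
\item[(a)] Its cells are the graphs with vertices labelled by certain cells, the \emph{generators}. A graph parametrizes the product of its labels, and composition is grafting. The identities are isolated points, and the boundary of a generator lies in the connected graphs.
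\item[(b)] The connected graphs with at least one vertex carry a smooth family of connected cobordisms. It is unbroken over each open generator, and grafting glues cores along broken seams.
\end{enumerate}
It is \emph{regular} if all parametrized spaces of solutions over open generators are cut out transversally.
\end{defn}

The cellular chains $\bQ=C^{cell}_{-*}(\Q;\lambda)$ form a dg PROP. As a graded PROP it is free on the generators.

\begin{lem}\label{lem:count}
If $\Q$ is regular, counting rigid solutions makes $CF$ a symmetric monoidal dg functor on $\bQ$.
\end{lem}
\begin{proof}
Let a generator act by its signed count of rigid solutions, using Lemma \ref{lem:or}, and extend freely. By regularity, a rigid solution over a graph is a collection of rigid solutions over its vertices. So every cell acts by its own count. We must check finiteness and compatibility with differentials.

Let $e$ be a generator. Over $P_e$ the curvature term in the energy identity is supported in the cores, and is bounded on $M$ or $\bar M$. Thus geometric energy is bounded by topological energy plus a constant. Topological energy is determined by the asymptotics and the index, or else is recorded by the Novikov variable. So Gromov compactness applies.

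Consider a limit of solutions in a space of dimension $m\le1$, lying over an open cell of dimension $\dim e-j$. That cell is a graph with labels $e_v$. The limit consists of a solution $u_v$ over each $e_v$, together with Floer trajectories and bubbles. Additivity of the index gives
\[
m=\sum_v(\operatorname{ind}u_v+\dim e_v)+j+\sum\operatorname{ind}(\text{trajectories})+\sum\mu(\text{bubbles}).
\]
Each term of the first sum is non-negative by regularity. Non-constant trajectories have index at least $1$, and non-constant bubbles have Maslov index at least $2$. For $m=0$ the space is therefore compact.

For $m=1$ there are no bubbles, and each end is of one of two types. Either $j=0$ and one trajectory of index one breaks off at an end, or $j=1$ and the limit is a rigid solution over $\partial P_e^\circ$. Each such configuration is regular, so it is the limit of exactly one end. This is the implicit function theorem if nothing breaks. Otherwise it is the gluing theorem, applied simultaneously at the broken seams with their common neck length. The ends of the first type contribute the commutator with the Floer differential, and those of the second type the action of $\partial e$.
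\end{proof}

Our starting point is a regular cellular PROP $\Q_0$ formed from three standard families \cite[\S\S3.3, 4.3, 5.2]{Ga}.
\begin{itemize}
\item The associahedra $\overline{\mathcal R}^d$, $d\geq2$, of discs with $d$ inputs and one output.
\item The cyclohedra $\overline{\check{\mathcal R}}{}^1_d$, $d\geq1$, of discs with $d$ boundary inputs and an interior output whose marker points to the last input. Their cores are annuli.
\item The spaces $\overline{\mathcal M}_k\cong(S^1)^k\times[0,1]^{k-1}$ of angle-decorated cylinders defining $\delta_k$. We use incremental angles and height differences as coordinates, and take the product cell structure. Where two heights agree, we attach by the forgetful map to $\overline{\mathcal M}_{k-1}$, which adds two adjacent incremental angles.
\end{itemize}
In cases (1) and (3), give every end level $1$. In case (2), use every assignment of levels in which the output level is the sum of the input levels. Choose consistent regular Floer data as usual. Put a seam in each long gluing neck, with parameter tapering to zero away from the corresponding boundary face. We choose the cores independently of the levels and labels.

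\subsection{The main construction}
For a connected $\Sigma$ with levels, let $\Q[\Sigma]$ be the space of points of $\Q$ together with a \emph{marking}, that is, an isotopy class of diffeomorphisms from the core to $\Sigma$. It is a principal $\Gamma(\Sigma)$-cover of the locus of points with core of type $\Sigma$.

\begin{lem}\label{lem:cone}
Let $\Q$ be regular, let $\Sigma$ be allowed, and let $X\subset\Q[\Sigma]$ be a finite subcomplex. The marked family over $X$ extends to a smooth marked family over
\[
X^+=X\times[0,1]\cup_{X\times\{1\}}\mathrm{Cone}(X),\qquad X=X\times\{0\},
\]
which is unbroken and regular over all new open cells. (If $X$ is empty, $X^+$ is a point.)
\end{lem}
\begin{proof}
Over $X\times\{\tau\}$ keep the cores and their Floer data, and multiply each seam parameter by $1-\tau$. This family is smooth, is unbroken for $\tau>0$, and has no seams at $\tau=1$. The marking reduces the structure group of the bundle of cores to the contractible identity component of the diffeomorphism group. After trivializing, the family at $\tau=1$ is a map from $X$ to the space of Floer data on $\Sigma$. It extends over the cone by Lemma \ref{lem:data}.

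For regularity, add to $K$ a sum $\sum_\nu c_\nu\chi_\nu K_\nu$. Here $\chi_\nu$ is a bump function supported in a trivializing open subset of $X^+\setminus X$. The form $K_\nu$ is supported in a small interior disc of the core missing the seams and, in the Liouville cases, in $\{r<1\}$. Take a countable dense collection of such terms. Let $(c_\nu)$ range over a Banach space of sequences decreasing fast enough to preserve continuity and smoothness of the family.

As in \cite[(9k)]{Se}, a non-zero element of the cokernel of a linearized operator is non-zero on a dense open subset of the connected completion. It therefore pairs non-trivially with one of these perturbations, provided that in the Liouville cases some point of the core maps to $\{r<1\}$.

Suppose no point does. Then the core maps to $\{r=1\}$, and Floer's equation gives $u^*\theta=\alpha$ there. The energy density is thus $u^*\omega=d\alpha\leq0$, so $du=X_r\otimes\alpha$ on the core. An output is then mapped to a time-one orbit or chord of $w_iX_r$ in $\partial\bar M$, contrary to the choice of $w_i$.

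So the universal space of solutions over each new open cell is regular. By the Sard-Smale theorem, a generic sequence $(c_\nu)$ works for all of them.
\end{proof}

\begin{prop}\label{prop:Q}
There is a regular cellular PROP $\Q\supset\Q_0$ such that $\Q[\Sigma]$ is contractible for every allowed $\Sigma$.
\end{prop}
\begin{proof}
Given $\Q_j$, apply Lemma \ref{lem:cone} to each diffeomorphism type of allowed $\Sigma$ and each finite subcomplex $X\subset\Q_j[\Sigma]$. Let $\Q_{j+1}$ be obtained by adjoining the cells of all the $X^+\setminus X$ as new free generators, attached through $X\to\Q_j$. By \eqref{rigid} its cells are again products of generators, with no quotients by finite groups. Regularity is a condition on each generator separately, so $\Q_{j+1}$ is regular.

Put $\Q=\bigcup_j\Q_j$. Then $\Q[\Sigma]$ is non-empty. Any finite subcomplex lies in some $\Q_j[\Sigma]$, and so is null-homotopic in $\Q_{j+1}[\Sigma]$.
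\end{proof}

\subsection{The Floer field theory}\label{sec:phi}
Fix such a $\Q$. A point of $\Q$ is a graph labelled by cores, and a path gives an isotopy class of diffeomorphisms. This defines a map of simplicial PROPs $\mathrm{Sing}\,\Q\to N\Surf$.

By induction on dimension, choose for each generator $e$ a singular fundamental chain, in the skeleton of its dimension, whose boundary is the chain already assigned to $\partial e$. Assign shuffle products to graphs. The choice is possible because the top homology of a skeleton injects into its cellular chains. On $\Q_0$, choose these chains inside the three compactified moduli spaces, independently of levels and labels. The result is a map of dg PROPs from cellular to singular chains. It is a quasi-isomorphism, by the skeletal filtration. Composing gives
\[
\pi:\bQ\to\bS,\qquad\text{and we set}\qquad\Phi=\pi_!CF .
\]

For each colour $x$ and level $i$, choose a vertex $\kappa$ of $\Q((x,i),(x,i+1))$ whose core is a strip or cylinder. It acts by a continuation map. Choose also a morphism in $\Surf$ from $\pi(\kappa)$ to the identity.

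\begin{lem}\label{lem:colim}
Let $\Q'\subset\Q$ be a cellular sub-PROP, possibly on fewer colours, containing the vertices $\kappa$ for the colours in $b$. Suppose that
\begin{equation}\label{cofinal}
\hocolim_i\Q'(a,(b,i))\to N\Surf(\pi a,b)
\end{equation}
is a weak equivalence for all lists $a$ of $\Q'$. Then \eqref{zigzag} induces an isomorphism
\[
\colim_iH^*CF(b,i)\cong H^*\big(\pi_!(CF|_{\bQ'})(b)\big).
\]
These isomorphisms are compatible with concatenation.
\end{lem}
\begin{proof}
The map $\pi$ and the chosen homotopies give a map of right $\bQ'$-modules from the telescope of the modules $\bQ'(-,(b,i))$ to $\bS(\pi-,b)$. It is a quasi-isomorphism by hypothesis. Apply $-\Lot_{\bQ'}CF$, which commutes with telescopes, and use Lemma \ref{lem:bar}.
\end{proof}

\begin{prop}\label{prop:phi}
$\Phi$ is an open-closed field theory, and $H^*\Phi(x)=\colim_iH^*CF(x,i)$ for every colour $x$.
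\end{prop}
\begin{proof}
If $i$ exceeds all levels in $a$, every edge of a graph from $a$ to $(b,i)$ meets a vertex. Apply Proposition \ref{prop:Q} to each connected component of a cobordism. It shows that $\Q(a,(b,i))$ maps by an equivalence onto the part of $N\Surf(\pi a,b)$ consisting of cobordisms with allowed components. These parts exhaust $N\Surf(\pi a,b)$, by Lemma \ref{lem:data}. So Lemma \ref{lem:colim} applies to every $b$, and the K\"unneth theorem finishes the proof.
\end{proof}

\section{Surface operations on the open sector}\label{sec:open}

In this section, a \emph{disc} is a cobordism which is topologically a disc and has only open ends. Let $\Q^{\disc}\subset\Q$ be the sub-PROP, on the open colours, generated by the generators whose cores are discs.

A disc cannot contain a broken closed seam, since an innermost one would cut off a piece violating \eqref{positive}. So $\Q^{\disc}$ is a subcomplex, and $\Q^{\disc}[D]=\Q[D]$ for every disc $D$. Define
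\[
\Hc=\pi_!(CF|_{\bQ^{\disc}}),
\]
and let $\OC:\Hc\to\Phi$ be the monoidal transformation induced by the inclusion $\bQ^{\disc}\subset\bQ$.

\begin{thm}\label{thm:discs}
For $\Q'=\Q^{\disc}$ and all open lists $a,b$, the map \eqref{cofinal} is a weak equivalence. Consequently $\Hc(b)\to\Phi(b)$ is a quasi-isomorphism for every open list $b$.
\end{thm}

The proof compares $\Q^{\disc}$ with a poset of ways to cut a surface into discs. We use Quillen's fibre lemma \cite[Proposition 1.6]{Qu}: a map of posets $f:\mathcal X\to\mathcal Y$ is a homotopy equivalence if all $f^{-1}(\mathcal Y_{\le y})$ are contractible, or if all $f^{-1}(\mathcal Y_{\ge y})$ are.

\subsection{Arc systems}
Fix a connected cobordism $\Sigma$ with only open ends. Arcs in $\Sigma$ end on the free boundary, and their endpoints may slide during isotopies. An arc is \emph{essential} unless it cuts off a disc containing at most one end of $\Sigma$. A \emph{system} is a set of essential isotopy classes with disjoint representatives. It \emph{fills} if it cuts $\Sigma$ into discs. Let $\mathcal P(\Sigma)$ be the poset of filling systems. The next lemma is a form of the ribbon graph description of moduli space.

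\begin{lem}\label{lem:fill}
$\mathcal P(\Sigma)$ is contractible.
\end{lem}
\begin{proof}
If $\Sigma$ is a disc, the empty system is a minimum. Otherwise, collapse each free boundary component to a marked point. We obtain a surface with non-empty boundary and with a marked point on every boundary circle, which is not an unpunctured polygon. By Hatcher's theorem \cite{Ha}, its poset of non-empty systems is contractible.

The filling systems containing a given non-empty system form the product of the posets $\mathcal P$ of the pieces. This product is contractible, by induction on the maximal size of a system. The fibre lemma now applies to the inclusion of $\mathcal P(\Sigma)$ into the non-empty systems.
\end{proof}

Let $E$ be a set of co-oriented essential arc classes whose underlying set $f(E)$ is a filling system. An arc may occur with both co-orientations. Form a directed graph with a vertex for each complementary disc, and an edge for each arc that occurs with just one co-orientation. A \emph{root} is a vertex whose disc contains an output of $\Sigma$. Call $E$ \emph{directed} if this graph has no directed cycle and every non-root vertex has an outgoing edge.

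Geometrically, we draw a doubly co-oriented arc as a strip with two outputs. Then $E$ is directed exactly when it presents $\Sigma$ as a composite of discs in $\Surf$. Let $\mathcal E$ be the poset of directed sets $E$, ordered by inclusion.

\begin{lem}\label{lem:directed}
$\mathcal E$ is contractible.
\end{lem}
\begin{proof}
Let $G$ be any finite directed graph with a set of roots, such that every vertex has a directed path to a root. Let $\mathrm{Or}(G)$ be the poset of acyclic sets of edges that contain an edge out of each non-root vertex. We first show that $\mathrm{Or}(G)$ is contractible.

Order the vertices, roots first, so that each non-root $v$ has an edge $e_v$ to an earlier vertex. Given an element of $\mathrm{Or}(G)$, delete all edges out of roots. Then, for each non-root $v$ in order, add $e_v$ and afterwards delete the other edges out of $v$. Adding $e_v$ creates no cycle, because at that stage all edges out of earlier vertices lead to still earlier ones. Each step is an order-preserving map comparable with the identity on the image of the previous step. The composite is constant, which proves the claim.

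Now consider $f:\mathcal E\to\mathcal P(\Sigma)$. Fix $A\in\mathcal P(\Sigma)$, and let $E$ be either empty or an element of $\mathcal E$ with $f(E)\subset A$. Let $G$ have a vertex for each disc of $\Sigma\setminus A$, and an edge for each co-oriented arc of $A$ whose opposite is not in $E$. Recording the singly co-oriented arcs gives an order-reversing bijection
\[
\{E'\in f^{-1}(A): E'\supset E\}\cong\mathrm{Or}(G).
\]
Every vertex of $G$ has a path to a root. Indeed, the arcs of $A\setminus f(E)$ can be crossed in both directions, and the singly co-oriented arcs of $E$ lead from each piece of $\Sigma\setminus f(E)$ to a piece containing an output. So these posets are contractible.

Taking $E$ empty shows that $f^{-1}(A)$ is contractible. The other choices of $E$ show, by the fibre lemma, that the inclusion $f^{-1}(A)\subset f^{-1}(\mathcal P(\Sigma)_{\le A})$ is an equivalence. A second application of the fibre lemma shows that $f$ is an equivalence, and Lemma \ref{lem:fill} concludes the proof.
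\end{proof}

\subsection{Generation by discs}

\begin{proof}[Proof of Theorem \ref{thm:discs}]
It suffices to treat one connected $\Sigma$, with fixed input levels. Let $\Sigma_i$ denote $\Sigma$ with all outputs at level $i$. Let $Z$ be the union of the $\Q^{\disc}[\Sigma_i]$ along the cellular inclusions given by composing with $\kappa$. The group $\Gamma(\Sigma)$ acts freely on $Z$, and we must show that $Z$ is contractible.

\emph{Step 1: each point $z\in Z$ determines an element $E(z)\in\mathcal E$.} Let $E(z)$ be the set of co-oriented classes of essential broken seams of $z$. It fills, since erasing inessential or repeated seams only merges discs along trees.

Two adjacent parallel seams cannot point towards each other, because the region between them would have no output. Thus the seams in one isotopy class either all point the same way, or diverge from a middle strip. Remove the strips between parallel essential seams. Each remaining region has an output, so each non-root vertex has an outgoing edge.

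Each such region is subdivided only by inessential seams. It therefore has a single piece adjacent to all the essential seams bounding it. A directed cycle for $E(z)$ would thus give a directed cycle in the graph $z$. So $E(z)$ is directed.

The set $E(z)$ is constant on open cells and can only grow on their boundaries. Hence $Z_E=\{z:E(z)\supset E\}$ is a subcomplex. The projection
\[
\hocolim_{E\in\mathcal E^{op}}Z_E\to Z
\]
is, over each open cell, a product with the contractible nerve of $\mathcal E_{\le E(z)}$. By induction over cells it is an equivalence. In view of Lemma \ref{lem:directed}, it remains to show that each $Z_E$ is contractible.

\emph{Step 2: reduction to levels.} For $z\in Z_E$ and $\beta\in E$, the broken seams of $z$ in the co-oriented class $\beta$ form a non-empty set, linearly ordered by the co-orientation. Let $\widetilde Z_E$ consist of points $z\in Z_E$ together with, for each $\beta$, a point of the simplex spanned by this set. Again by induction over cells, $\widetilde Z_E\to Z_E$ is an equivalence.

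The space $\widetilde Z_E$ is the realization of a multi-semisimplicial space, with one direction for each $\beta$. In multidegree $(k_\beta)$, it consists of points of $Z$ with $k_\beta+1$ chosen seams in each class $\beta$. Cut along the chosen seams. The pieces are discs $D$, whose types and acyclic gluing pattern depend only on $E$ and $(k_\beta)$. Discs have trivial mapping class groups. So the space in this multidegree is the disjoint union, over all assignments of levels to the chosen seams, of the products $\prod_D\Q[D]$. For the pieces containing outputs of $\Sigma$, the union over $i$ is understood.

By Proposition \ref{prop:Q}, each product is contractible or empty. It is non-empty exactly when every piece containing no output of $\Sigma$ is allowed. Hence $Z_E$ is equivalent to the realization $\Lambda$ of the multi-semisimplicial set of level assignments with this property. An element consists of a non-empty sequence of levels for each $\beta$, and face maps delete terms.

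\emph{Step 3: $\Lambda$ is contractible.} Fix a finite subcomplex of $\Lambda$. Since the gluing pattern of $E$ is acyclic, we can choose levels $N_\beta$, working downstream from the inputs, with two properties. They exceed all levels occurring in the subcomplex. Also, whenever $\beta$ leaves a piece, $N_\beta$ is at least the sum of the $N_{\beta'}$ and the external input levels entering that piece. These levels define a vertex of $\Lambda$, by Lemma \ref{lem:data}.

Now treat the $\beta$ in the reverse order. For each one, append $N_\beta$ to its sequence and move linearly to this new vertex. This homotopy stays in $\Lambda$. There is something to check only in case (2). The sequence remains non-decreasing, and the output level of the piece that $\beta$ leaves can only increase. The piece that $\beta$ enters either contains an output of $\Sigma$, or has an outgoing class $\beta''$ already moved to $N_{\beta''}$, which dominates the sum of its input levels. At the end, the subcomplex has been contracted to the vertex $(N_\beta)$.

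Thus $Z$ is contractible. The last assertion of the theorem follows from Lemma \ref{lem:colim}, applied to $\Q^{\disc}$ and to $\Q$.
\end{proof}

\section{Open-closed maps of field theories}\label{sec:oc}

\subsection{Universal operations}
Let $m^d$, $o_d$ and $\delta_k$ be the images in $\bS$ of the top cells of $\overline{\mathcal R}^d$, $\overline{\check{\mathcal R}}{}^1_d$ and $\overline{\mathcal M}_k$. By our choices they do not depend on levels. The boundary formulae for these cells are the usual ones \cite{Se,Ab10,Ga}. They say that the $m^d$ satisfy the $\ainf$ relations, that the $o_d$ satisfy the equation of a chain map out of the Hochschild complex, and that the $\delta_k$ satisfy the $S^1$-complex relations.

Consequently every lax symmetric monoidal dg functor $\Psi$ on $\bS$ has an $\ainf$ category $\A_\Psi$ with morphism complexes $\Psi(L,L')$, an $S^1$-complex $\Psi(c)$, and a chain map
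\[
\oc_\Psi:\CH_*(\A_\Psi)[-n]\to\Psi(c).
\]
All three are strictly natural in $\Psi$. The disc without inputs makes $\A_\Psi$ cohomologically unital.

\subsection{The circle action}
Recall from \cite[\S3]{Ga} that $\CH^{nu}_*$ is spanned by \emph{check} words, which form $\CH_*$, and \emph{hat} words, which are shifted by one degree. The differential of a hat word is its bar differential plus two check words: the same word and its cyclic rotation. The operator $B$ sends a check word to the signed sum of its rotations, viewed as hat words, and kills hat words.

\begin{prop}\label{prop:cyclic}
For one of the two orientations of the circle, $\oc_\Psi$ extends to a homomorphism of $S^1$-complexes $\widetilde{\oc}_\Psi:\CH^{nu}_*(\A_\Psi)[-n]\to\Psi(c)$, strictly natural in $\Psi$.
\end{prop}
\begin{proof}
We look for universal operations $o^k$, given by chains in $\bS$, with $o^0=(o_d)$ on check words and
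\begin{equation}\label{cyc}
\partial o^k=o^{k-1}B-\sum_{i=1}^k\delta_i\,o^{k-i}\qquad(o^{-1}=0).
\end{equation}
Here $\partial$ is the commutator with the differentials. On words of length $d$, the operation $o^k$ is to be a chain on the groupoid of annuli with one closed output and $d$ open inputs in the given cyclic order. Its dimension is $d-1+2k$ for check words and $d+2k$ for hat words. The nerve of this groupoid is $B\Z\simeq S^1$, the equivalence being the angle between the marker and any one input.

We induct on $k$ and, for each $k$, on the length, first for check words and then for hat words. At each step \eqref{cyc} prescribes the boundary of the new chain, and the earlier equations show that the prescribed boundary is a cycle. Cycles of dimension at least two bound. Three cases remain.

\emph{Hat words with $k=0$, $d=1$.} The two check terms cancel, so we may choose any $1$-cycle $\gamma$.

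\emph{Hat words with $k=0$, $d=2$.} The prescribed boundary is $\pm\gamma\circ m^2$ plus the cycle formed by $o_2$ and its cyclic rotation. Along one of these two paths, the first input travels once round the boundary relative to the marker. Along the other it stays at the marker. So that cycle generates the integral $H_1$. Composition with $m^2$ is an isomorphism on $H_1$, so the obstruction vanishes when $\gamma$ represents the appropriate generator.

\emph{Check words with $k=1$, $d=1$.} The prescribed boundary is $\pm\gamma-\delta_1o_1$. Both terms are generators, so it bounds for one choice of sign of $\delta_1$. Reversing the orientation of the circle replaces $\delta_k$ by $(-1)^k\delta_k$.
\end{proof}

We orient the circle accordingly. The second case is the sector decomposition of \cite[\S5.3]{Ga} for two inputs.

\subsection{The closed sector of $\Hc$}
Let $b$ be any list. For an open list $a$, put
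\[
\bC_b(a)=\bigoplus_{d\geq1}\ \bigoplus_{\ell}\ \bS(a,\ell b)[d-1],\qquad \ell=\big((L_0,L_1),\dots,(L_{d-1},L_0)\big).
\]
Give this the Hochschild differential, defined by composing the outputs $\ell$ with cyclic permutations and with the $m^j$. Composition with the $o_d$ is a chain map
\begin{equation}\label{univ}
\bC_b(a)[-n]\to\bS(a,cb),
\end{equation}
which commutes with precomposition in $a$.

\begin{prop}\label{prop:tether}
The map \eqref{univ} is a quasi-isomorphism.
\end{prop}
\begin{proof}
Both sides split according to the type $\Sigma$ of the glued cobordism from $a$ to $cb$. Fix $\Sigma$, and let $C$ be its first output. Since $a$ is open, \eqref{positive} shows that the component containing $C$ has free boundary.

A \emph{tether} is an embedded arc from the interval $C\setminus\{0\}$ to the free boundary. Let $T_{d-1}$ be the set of isotopy classes of $d$ disjoint tethers, ordered along $C\setminus\{0\}$. Parallel tethers are permitted. Deleting and doubling tethers makes $T_\bullet$ a simplicial set. It is the one associated with the ordered simplicial complex $T$ of systems of distinct tether classes.

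\emph{Step 1: $T$ is contractible.} We use Hatcher's surgery flow \cite{Ha,HV}. Slide the starting points to one point $p$, and collapse each free boundary component to a point. Fix a tether $\beta$, and put a given system in minimal position with $\beta$. If there are crossings, take the one closest to $p$ along $\beta$, and let $\gamma$ be the tether through it. Form the arc that follows $\beta$ from $p$ to this crossing and then follows $\gamma$ to the free boundary.

This arc is again a tether. It can be made disjoint from the whole system, and it crosses $\beta$ fewer times than $\gamma$ does. The construction gives the same result on any subsystem containing $\gamma$. These are the conditions under which the surgeries define a deformation retraction of $T$ onto the star of $\beta$, which is contractible.

\emph{Step 2: markings.} Let $Y_d$ be a standard annulus from $\ell$ to $c$. Equip it with $d$ disjoint tethers ending, in order, on the free intervals $L_0,\dots,L_{d-1}$. The radial arcs identify every fibre over $\overline{\check{\mathcal R}}{}^1_d$ with $Y_d$, up to isotopy, because the marker points at the last input.

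Suppose a disc $D$ with $j$ inputs is attached to $Y_{d-j+1}$ as in a term of the Hochschild differential. There is a unique isotopy class of identifications $Y_{d-j+1}\circ D\cong Y_d$ that takes the tethers to a subset of the tethers. These identifications are transitive, and they agree with the radial ones on the boundary of $\overline{\check{\mathcal R}}{}^1_d$.

Let $\widetilde{\bC}$ be defined like the $\Sigma$-summand of $\bC_b(a)$, but with untwisted coefficients, using the groupoids of objects $\Sigma'\in\Surf(a,\ell b)$ equipped with a marking $Y_d\circ\Sigma'\cong\Sigma$. The identifications above lift the Hochschild differential to $\widetilde{\bC}$. They also lift \eqref{univ} to a $\Gamma(\Sigma)$-equivariant chain map $\widetilde{\bC}\to\widetilde{\bS}$, where $\widetilde{\bS}$ is the chain complex of the contractible groupoid of objects marked by $\Sigma$.

Both complexes consist of free $\K\Gamma(\Sigma)$-modules in non-negative dimensions. Gluing gives $\lambda_{\Sigma'}[-n]\cong\lambda_\Sigma$. So the $\Sigma$-summand of \eqref{univ} is obtained from the lifted map by applying $-\otimes_{\K\Gamma(\Sigma)}\lambda_\Sigma$. It therefore suffices to show that the lifted map is a quasi-isomorphism.

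\emph{Step 3: the length filtration.} A marked $\Sigma'$ determines an element of $T_{d-1}$, namely the image of the tethers of $Y_d$. Conversely, given $d$ tethers, a regular neighbourhood of $C$ and the tethers is a copy of $Y_d$. Its complement $\Sigma'$ has $d$ new open outputs, and each new component contains one of them. So $\Sigma'$ satisfies \eqref{positive}. Its mapping class group is the stabilizer of the tethers. Thus the groupoid of marked $\Sigma'$, summed over all $\ell$ of length $d$, is equivalent to the discrete set $T_{d-1}$.

Filter $\widetilde{\bC}$ by $d$. The first page consists of the groups $\K[T_{d-1}]$, in a single row. Its differential comes from the $d$ terms involving $m^2$. Each deletes one tether, and the signs are those of the ordinary Hochschild differential. So the first page is the chain complex of $T_\bullet$. By Step 1, $\widetilde{\bC}$ has homology $\K$, in dimension zero. The map to $\widetilde{\bS}$ takes a vertex with $d=1$ to a vertex, up to sign, so it is a quasi-isomorphism.
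\end{proof}

\begin{prop}\label{prop:H}
$\Hc$ is an open-closed field theory, and $\oc_\Hc$ is a quasi-isomorphism.
\end{prop}
\begin{proof}
Regard \eqref{univ} as a map of right $\bQ^{\disc}$-modules and apply $-\Lot_{\bQ^{\disc}}CF$. By Lemma \ref{lem:bar} we get, for every $b$, a quasi-isomorphism
\begin{equation}\label{hoch}
\bigoplus_{d,\ell}\Hc(\ell b)[d-1-n]\to\Hc(cb),
\end{equation}
where the left side has the Hochschild differential.

We show by induction on the number of closed colours in $b$ that $\bigotimes_{x\in b}\Hc(x)\to\Hc(b)$ is a quasi-isomorphism. For open $b$ this follows from Theorem \ref{thm:discs} and Proposition \ref{prop:phi}. For the list $cb$, the inductive hypothesis shows that each map $\Hc(\ell)\otimes\Hc(b)\to\Hc(\ell b)$ is a quasi-isomorphism. Filter by $d$, and compare \eqref{hoch} for $b$ with \eqref{hoch} for the empty list. It follows that $\Hc(c)\otimes\Hc(b)\to\Hc(cb)$ is a quasi-isomorphism, which completes the induction.

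Finally, $\oc_\Hc$ is the composite of \eqref{hoch}, for $b$ empty, with the map induced by the quasi-isomorphisms $\bigotimes_{x\in\ell}\Hc(x)\to\Hc(\ell)$.
\end{proof}

\subsection{Proof of the main theorem}\label{sec:compare}
We first identify the structures underlying $\Phi$. By the definition of $\Q_0$, its top cells act on $CF$ by the usual $\ainf$ operations, open-closed map and operators $\delta_k$. The transformations
\begin{equation}\label{zz}
CF\xleftarrow{\ \sim\ }CF'\longrightarrow\Phi\circ\pi
\end{equation}
of Lemma \ref{lem:bar} commute strictly with all of these.

In cases (1) and (3), continuation maps are quasi-isomorphisms. By Proposition \ref{prop:phi}, both maps in \eqref{zz} are then quasi-isomorphisms at level $1$. They identify $\A_\Phi$ with $\f$, the $S^1$-complex $\Phi(c)$ with $CF^*(M)$, and $\oc_\Phi$ with $\oc$.

In case (2), we use the Hamiltonian form of Abouzaid and Seidel's definition of $\f$ by localization; see \cite[\S3]{GPS}. Let $\mathcal O$ have objects $(L,i)$ for $i\in\Z$. Its morphisms from $(L,i)$ to $(L',j)$ are $CF((L,L'),j-i)$ if $i<j$, and otherwise only multiples of formal identities. Its operations are given by $\Q_0$. Then $\f$ is the localization of $\mathcal O$ at the continuation elements $(L,i)\to(L,i+1)$, which count discs without inputs. Its cohomological morphism spaces are $\colim_jH^*CF((L,L'),j)$.

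After replacing $CF$ by $CF'$, and $\A_\Phi$ by a strictly unital model, \eqref{zz} defines a functor $\mathcal O\to\A_\Phi$ that forgets $i$. It sends continuation elements to cohomological identities, so it factors through $\f$. The resulting functor is a quasi-equivalence by Proposition \ref{prop:phi}. On a Hochschild word of total level $N$, \eqref{zz} identifies $\oc_\Phi$ with the usual count of discs whose interior output has slope $Nw$. So $\oc_\Phi$ is the open-closed map of this model.

For the circle action in case (2), argue as in Proposition \ref{prop:cyclic} on the spaces of cylinders in $\Q$ and $\Surf$, which are homotopy circles. The only possible obstruction to extending $\kappa$ to a homomorphism of $S^1$-complexes is the $1$-cycle $\delta_1\kappa-\kappa\delta_1$, which is null-homologous. The homotopy from $\pi(\kappa)$ to the identity then extends as well, since its obstructions have even dimension at least two. Hence \eqref{zz} gives a homomorphism of $S^1$-complexes from $\hocolim_iCF'(c,i)\simeq CF^*(M)$ to $\Phi(c)$. It is a quasi-isomorphism by Proposition \ref{prop:phi}.

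\begin{proof}[Proof of Theorem \ref{main}]
The functors $\Phi$ and $\Hc$ are field theories by Propositions \ref{prop:phi} and \ref{prop:H}, and $\OC$ is a morphism by construction. Part (i) was just proved. Part (ii) is the definition of $\Hc$ together with Theorem \ref{thm:discs}.

For (iii), naturality in Proposition \ref{prop:cyclic} gives an equality of homomorphisms of $S^1$-complexes
\[
\OC\circ\widetilde{\oc}_\Hc=\widetilde{\oc}_\Phi\circ\CH^{nu}_*(\A_\Hc\to\A_\Phi).
\]
The map $\widetilde{\oc}_\Hc$ is a quasi-isomorphism by Proposition \ref{prop:H}. The quasi-equivalences $\A_\Hc\simeq\A_\Phi\simeq\f$ induce quasi-isomorphisms of $S^1$-complexes on $\CH^{nu}_*$ \cite[\S3.2]{Ga}. Under these identifications, $\OC:\Hc(c)\to\Phi(c)$ is $\widetilde{\oc}_\Phi$, whose underlying chain map restricts to the open-closed map on $\CH_*$.
\end{proof}

\appendix
\section{Orientations}

Let $u$ be a map from the completion of an unbroken $\Sigma$, satisfying the boundary and asymptotic conditions, with linearized operator $D_u$. Write $|\det D_u|$ for the $\K$-line of orientations, in degree $-\operatorname{ind}D_u$. Let $o_{in}$ and $o_{out}$ be the tensor products of the graded lines generated by its asymptotics in the Floer complexes. The following is the standard Spin orientation argument (see \cite[\S8.1]{FOOO} and \cite[\S11]{Se}), in the form that we use.

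\begin{lem}\label{lem:or}
There are isomorphisms of graded lines
\[
\lambda_\Sigma\otimes o_{in}\cong|\det D_u|\otimes o_{out},
\]
compatible with deformations, diffeomorphisms, disjoint unions and gluing.
\end{lem}
\begin{proof}
Call an end of a linear Cauchy-Riemann problem \emph{standard} if it is identified with an end of $\bar\partial_\Sigma$. For each orbit or chord $y$, choose an operator on a cylinder or strip with standard input and with output the linearization at $y$. For a chord, give its boundary conditions orientations and Spin structures extending the given ones. Capping the standard input with an invertible operator produces the operator that defines the orientation line of $y$.

Traversing the same path of asymptotic data backwards gives an operator with input $y$ and standard output. The gluing of the two is canonically homotopic to a translation-invariant operator, so their determinants are inverse to each other.

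Glue these operators to all ends of $D_u$. The result is an operator $D$ with standard ends and Spin boundary condition. It suffices to identify $|\det D|$ with $\lambda_\Sigma$. Add a trivial summand, which cancels from both sides, so that the rank is at least three. The Spin group is then simply connected. So the Spin trivializations at the ends extend over the free boundary, uniquely up to homotopy.

Pinch off a circle parallel to each boundary circle of the surface that contains free boundary. This decomposes both $D$ and $\bar\partial_\Sigma$ into the same trivialized problems on discs, together with problems on a surface without boundary. The latter deform through a convex set to complex linear ones, and so are canonically oriented. This gives the identification. It depends only on the homotopy class of the boundary trivialization, so it is natural under deformations, diffeomorphisms and disjoint unions.

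Equivalently, extend the trivialization over the surface away from interior discs carrying the relative Chern number, and pinch these off as complex oriented spheres. Such trivializations glue along standard ends, and the two auxiliary operators at a glued end cancel. This proves compatibility with gluing. In the $\Z$-graded case the relative Chern number vanishes, so the degrees agree.
\end{proof}

For a rigid regular solution over a cell $e$, the operator $D_u$ is injective with cokernel $Te$. An orientation of $e$ and an element of $\lambda_\Sigma$ therefore give a map $o_{in}\to o_{out}$. This is the contribution of the solution in Lemma \ref{lem:count}.

\end{document}
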